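\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\def\Cc{\mathcal C}\def\Ec{\mathcal E}\def\Fc{\mathcal F}\def\Gc{\mathcal G}
\def\Hc{\mathcal H}\def\Lc{\mathcal L}\def\Nc{\mathcal N}\def\Pc{\mathcal P}
\def\Rc{\mathcal R}\def\Tc{\mathcal T}\def\Wc{\mathcal W}
\def\E{\mathbb E}\def\F{\mathbb F}\def\G{\mathbb G}\def\P{\mathbb P}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\eps{\varepsilon}\def\1{\mathbf 1}\def\dw{\mathbf d}
\def\op{\mathrm{op}}\def\cl{\mathrm{cl}}
\DeclareMathOperator{\osc}{osc}

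\title{Sharp convergence rates for path-dependent\\ mean field games without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quantitative limit theorem for $N$-player stochastic differential
games with bounded Lipschitz data and common noise. No monotonicity,
convexity, smallness or uniqueness is assumed. For path-dependent data, every
$\eps$-Nash equilibrium lies within $C(\log N)^{-1/2}$, in the Wasserstein
distance of the supremum norm, of a weak mean field equilibrium with optimality
gap at most $\eps+C(\log N)^{-1/2}$. Both error terms are of optimal order. For
Markovian data, both are bounded by a negative power of $N$. The theorem covers
open-loop equilibria with controlled and degenerate volatilities, and
closed-loop equilibria when the volatilities are uncontrolled and the
idiosyncratic one is invertible. The proof combines a streaming quantizer for
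It\^o paths with two couplings for arbitrarily dependent It\^o processes. As
applications, closed-loop equilibria are shown to be approximate open-loop
equilibria with the same error, and the sharp convergence rate for
path-dependent McKean--Vlasov control is identified.
\end{abstract}

\noindent\textbf{MSC2020 subject classification:}
Primary 91A16; Secondary 49N80, 60B10, 60K35, 93E20.

\tableofcontents

\section{Introduction}

Let $N$ players control diffusions $X^1,\dots,X^N$ in $\R^d$, driven by
independent Brownian motions and a common noise. Suppose that the dynamics and
the cost of each player depend on its own path and on the empirical path law
\[
 \mu^N:=\frac1N\sum_{i=1}^N\delta_{X^i}.
\]
For independent copies of an It\^o process, He and Yuan \cite{HY} proved that
$\mu^N$ converges at the sharp rate $(\log N)^{-1/2}$ in the Wasserstein
distance of the supremum norm, and they extended this rate to uncontrolled
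McKean--Vlasov systems. Nash equilibria are much less structured. Each control
may depend on every noise, $\mu^N$ need not concentrate, and no limit process
is available in advance for a coupling. Compactness arguments show that limit
points are weak mean field equilibria \cite{Fischer,L16,L20,LLF}, but give no
rate. The known rates concern games whose structure forces the mean field
equilibrium to be unique. Two questions remain. Is there a rate for general
games? If so, what is the best rate on path space?

We answer both for bounded Lipschitz data. The \emph{regret} of a strategy is
what can be gained by deviating from it, so that equilibria have regret zero.
Put
\[
 r_N:=(\log N)^{-1/2}\ \text{ for path-dependent data},\qquad
 r_N:=N^{-1/(22d+30)}\ \text{ for Markovian data}.
\]
Theorem~\ref{thm:open} associates with \emph{every} strategy profile $\alpha$
of the $N$-player game a mean field control $\bar\alpha$ and its conditional
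law $\nu$, such that
\[
 \operatorname{dist}(\mu^N,\nu)\le Cr_N,\qquad
 \big|\Rc(\bar\alpha,\nu)-\Rc_N^{\op}(\alpha)\big|\le Cr_N .
\]
Here $\Rc$ is the mean field regret and $\Rc_N^{\op}$ is the average open-loop
regret of the players. Both volatilities may be controlled and degenerate.
Theorem~\ref{thm:closed} bounds $\Rc(\bar\alpha,\nu)$ by the closed-loop regret
plus $Cr_N$, for uncontrolled volatilities and nondegenerate idiosyncratic
noise. In that game the other players react to a deviation, and their feedback
rules are only assumed measurable.

Proposition~\ref{prop:converse} supplies the converse for open-loop games.
Proposition~\ref{prop:sharp} shows that $(\log N)^{-1/2}$ is optimal, both for
the distance and for the regret. In the Markovian case the exponent has the
right order $1/d$, but we do not determine its optimal value.

Two applications follow. Proposition~\ref{prop:loop} states that a closed-loop
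equilibrium, read as a family of processes, has open-loop regret at most
$Cr_N$. Proposition~\ref{prop:control} gives the sharp rate $(\log N)^{-1/2}$
for the value of a path-dependent McKean--Vlasov control problem.

The proofs have three ingredients. The first, Lemma~\ref{lem:code}, is a
streaming code. It reads an It\^o path once, from left to right, and retains
the whole past to accuracy $O(1/n)$ with $O(n^2)$ bits of memory. For
$n^2\asymp\log N$, most memory states are shared by many players.

The second, Theorem~\ref{thm:agent}, lets an agent with an independent Brownian
motion shadow $N$ arbitrarily dependent It\^o processes. At each moment the
agent borrows the coefficients of one of them. It switches among those which
share its memory state, with probabilities given by a smoothed posterior. This
produces the mean field control.

The third, Theorem~\ref{thm:players}, goes in the opposite direction and gives
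optimality of that control. A mean field deviator sees all $N$ noises and has a
further independent one. A player who wants to imitate it must use a noise on
which the other players, and the deviator, may depend in any way. This can fail
for a given player. We show that it succeeds on average over the players, also
after the changes of measure caused by closed-loop deviations.

\subsection{Related work}

Weak mean field equilibria were introduced by Carmona, Delarue and Lacker
\cite{CDL}. Lacker \cite{L16} and Fischer \cite{Fischer} described the limits
of open-loop equilibria. Closed-loop limits were identified by Lacker
\cite{L20}, and with common noise by Lacker and Le Flem \cite{LLF} and Djete
\cite{Djete}. Iseri and Zhang \cite{IZ} study the limit of the set of
equilibrium values. Theorems~\ref{thm:open} and~\ref{thm:closed} are
finite-$N$ counterparts of the convergence theorems of \cite{L16,L20}, for
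bounded Lipschitz data.

Rates of convergence have been obtained from smooth solutions of the master
equation \cite{CDLL}, and from forward--backward equations under monotonicity
or smallness conditions \cite{LT,JT,CJR,BH}. Possama\"i and Tangpi \cite{PT}
treat non-Markovian games with controlled drift, under dissipativity and
further conditions that give uniqueness. These rates are faster than ours where
they apply. To our knowledge, no rate was known for arbitrary equilibria under
Lipschitz conditions alone, even for Markovian games.

For cooperative control, convergence was proved by Lacker \cite{L17} and by
Djete, Possama\"i and Tan \cite{DPT}. Markovian rates appear in
\cite{CDJS,DDJ}. Munoz \cite{Munoz} found the optimal Markovian rate for
constant nondegenerate volatility, using a ``shadow flow'' which borrows the
controls of the particles and is recoupled to them by optimal transport. The
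starting idea and the name of our Theorem~\ref{thm:agent} come from that paper.
Its estimates use the heat semigroup, which is not available here.

Several other devices are borrowed. The count behind our code adapts the dyadic
coding of \cite[Proposition~4.2]{HY}; adapted quantization is studied, for a
different purpose, in \cite{HY2}. Resampling the past given the present state
is the mimicking idea of \cite{BS}. Smoothing in order to freeze a policy over
short intervals goes back to Krylov \cite{Krylov}. Averaging the Girsanov
densities of unilateral deviations is the key observation of \cite{L20}.

Section~\ref{sec:main} contains the setting and the main statements,
Section~\ref{sec:app} the applications, and Section~\ref{sec:proofs} all
proofs.

\section{Main results}\label{sec:main}

\subsection{Notation and conventions}

Fix $T>0$, integers $d,m\ge1$ and $m_0\ge0$, and a Polish action space $A$. We
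write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, and
$\Cc^d:=C([0,T];\R^d)$. Two cases are treated together:
\begin{align*}
 &\text{(P)} && \|x\|_t:=\sup_{s\le t}|x_s|, && r_N:=(\log N)^{-1/2},\\
 &\text{(M)} && \|x\|_t:=|x_t|, && r_N:=N^{-1/(22d+30)}.
\end{align*}
For $\nu,\nu'\in\Pc_2(\Cc^d)$, let $\dw_t(\nu,\nu')^2$ be the infimum of
$\int\|x-x'\|_t^2\,d\pi$ over their couplings $\pi$. The quadratic Wasserstein
distance on $\R^d$ is $\Wc_2$. Throughout, $N\ge2$ and $\rho:=2d+10$.

\begin{assumption}\label{ass:main}
The maps $b,\sigma,\sigma_0,f$ on $[0,T]\times\Cc^d\times\Pc_2(\Cc^d)\times A$
take values in $\R^d$, $\R^{d\times m}$, $\R^{d\times m_0}$ and $\R$. They are
Borel, bounded by $L\ge1$, and each $\phi$ among them satisfies
\[
 |\phi(t,x,\nu,a)-\phi(t,x',\nu',a)|\le L\big(\|x-x'\|_t+\dw_t(\nu,\nu')\big).
\]
The terminal cost $g(x,\nu)$ satisfies the same conditions with $t=T$. The
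initial law $\lambda$ satisfies $\int|x|^\rho\,d\lambda\le L$.
\end{assumption}

No continuity in $t$ or $a$ is required. Constants $C$ depend only on
$d,m,m_0,T,L$.

\medskip\noindent\textbf{The mean field game.}
An \emph{environment} is a filtered probability space $(\Omega^0,\G,\P^0)$,
$\G=(\Gc_t)$, with an $m_0$-dimensional $\G$-Brownian motion $W^0$. The
filtration may be larger than that of $W^0$. The \emph{private space}
$(\Omega^1,\P^1)$ is the canonical space of three independent objects:
$\xi\sim\lambda$, a uniform variable $U$, and an $m$-dimensional Brownian
motion $B$. On the product we use $\P=\P^0\otimes\P^1$ and the filtration
$\F$ given by $\Fc_t:=\Gc_t\otimes\sigma(\xi,U,B_s:s\le t)$. Expectation and
law under $\P^1$ are written $\E^1$ and $\Lc^1$. They are the conditional
expectation and law given $\Gc_T$.

A \emph{flow} is a random element $\nu$ of $\Pc_2(\Cc^d)$ whose image under
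stopping at $t$ is $\Gc_t$-measurable for all $t$. A \emph{control} is an
$\F$-progressive $A$-valued process $\alpha$. Its state and cost against $\nu$
are
\begin{gather}
 dY_t=b(t,Y,\nu,\alpha_t)\,dt+\sigma(t,Y,\nu,\alpha_t)\,dB_t
 +\sigma_0(t,Y,\nu,\alpha_t)\,dW^0_t,\qquad Y_0=\xi,\label{eq:state}\\
 J(\alpha,\nu):=\E\Big[\int_0^Tf(t,Y,\nu,\alpha_t)\,dt+g(Y,\nu)\Big].\notag
\end{gather}

\begin{definition}
The pair $(\alpha,\nu)$ is \emph{consistent} if $\nu=\Lc^1(Y)$. Its regret is
\[
 \Rc(\alpha,\nu):=J(\alpha,\nu)-\inf_\beta J(\beta,\nu),
\]
where $\beta$ ranges over all controls. A consistent pair with regret at most
$\eps$ is a \emph{weak $\eps$-equilibrium}.
\end{definition}

By Picard iteration, every control belongs to exactly one consistent pair. As
in \cite{CDL}, the word ``weak'' indicates that $\nu$ need not be a function of
$W^0$.

\medskip\noindent\textbf{The $N$-player game.}
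An \emph{$N$-player environment} also carries i.i.d.\ $\Gc_0$-measurable
$\xi^1,\dots,\xi^N\sim\lambda$ and processes $W^1,\dots,W^N$ in $\R^m$, such
that $(W^0,\dots,W^N)$ is a $\G$-Brownian motion. A \emph{profile}
$\alpha=(\alpha^1,\dots,\alpha^N)$ consists of $\G$-progressive $A$-valued
processes. The states solve
\[
 dX^i_t=b(t,X^i,\mu^N,\alpha^i_t)\,dt+\sigma(t,X^i,\mu^N,\alpha^i_t)\,dW^i_t
 +\sigma_0(t,X^i,\mu^N,\alpha^i_t)\,dW^0_t,\qquad X^i_0=\xi^i,
\]
and player $i$ pays
$J_i:=\E[\int_0^Tf(t,X^i,\mu^N,\alpha^i_t)\,dt+g(X^i,\mu^N)]$.

\medskip\noindent\textbf{Randomization.}
We split $U$ into a sequence of independent uniform variables. To \emph{draw}
from a kernel means to sample from it with an unused one. Optimal couplings are
always chosen measurably in their marginals \cite[Corollary~5.22]{Villani}. On
product spaces we take versions that are measurable for the uncompleted product
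filtration. By Fubini's theorem, \emph{freezing} a factor that carries none of
the driving noises then turns controls into controls and solutions into
solutions, for almost every frozen value. In particular, independent
randomization cannot lower an infimum of costs.

\subsection{Open-loop equilibria}

Let $J_i^{\op}(\beta)$ be the cost of player $i$ when $\alpha^i$ is replaced by
a $\G$-progressive process $\beta$ and the other control processes are kept.
Set
\[
 \Rc_N^{\op}(\alpha):=\frac1N\sum_{i=1}^N\Big(J_i-\inf_\beta J_i^{\op}(\beta)\Big).
\]
Every open-loop $\eps$-Nash equilibrium has $\Rc^{\op}_N\le\eps$.

\begin{theorem}[Open-loop rate]\label{thm:open}
Let Assumption~\ref{ass:main} hold. For every profile $\alpha$ on an $N$-player
environment, there is a consistent pair $(\bar\alpha,\nu)$ on the same
environment such that
\begin{equation}\label{eq:close}
 \sup_{t\le T}\E\,\dw_t(\mu^N,\nu)^2\le Cr_N^2,\qquad
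 \Big|J(\bar\alpha,\nu)-\frac1N\sum_{i=1}^NJ_i\Big|\le Cr_N,
\end{equation}
and
\begin{equation}\label{eq:regret}
 \big|\Rc(\bar\alpha,\nu)-\Rc_N^{\op}(\alpha)\big|\le Cr_N .
\end{equation}
Moreover, $\Lc^1(\bar\alpha_t)=\frac1N\sum_i\delta_{\alpha^i_t}$ for every $t$.
\end{theorem}

\begin{proof}
See Subsection~\ref{sec:proof-main}.
\end{proof}

The converse is the classical direction of the theory. It shows that the class
of weak $\eps$-equilibria is not too large.

\begin{proposition}\label{prop:converse}
Let Assumption~\ref{ass:main} hold, and let $(\bar\alpha,\nu)$ be a weak
$\eps$-equilibrium. On an extension of its environment there is a profile which
satisfies \eqref{eq:close} and is an open-loop $(\eps+Cr_N)$-Nash equilibrium.
\end{proposition}

\begin{proof}
See Subsection~\ref{sec:proof-converse}.
\end{proof}

\subsection{Closed-loop equilibria}

\begin{assumption}\label{ass:closed}
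We have $m=d$, the maps $\sigma$ and $\sigma_0$ do not depend on $a$, and
$\sigma$ is invertible with $|\sigma^{-1}|\le L$.
\end{assumption}

For a $\G$-progressive $\beta$, let $\P^{i,\beta}$ have as density the
stochastic exponential of $\int\theta\cdot dW^i$, where
\begin{equation}\label{eq:theta}
 \theta_t:=\sigma^{-1}(t,X^i,\mu^N)
 \big[b(t,X^i,\mu^N,\beta_t)-b(t,X^i,\mu^N,\alpha^i_t)\big].
\end{equation}
Define
\[
 J_i^{\cl}(\beta):=\E^{\P^{i,\beta}}\Big[\int_0^Tf(t,X^i,\mu^N,\beta_t)\,dt+g(X^i,\mu^N)\Big],
\]
and define $\Rc^{\cl}_N$ like $\Rc_N^{\op}$, with $J_i^{\cl}$ in place of
$J_i^{\op}$.

This includes the game in feedback form. Suppose that each $\alpha^j$ is a
nonanticipative Borel function of $(X^1,\dots,X^N,W^0)$, and let $\G$ be the
filtration of these processes. By Girsanov's theorem, $\P^{i,\beta}$ gives the
unique weak solution when player $i$ adopts the feedback $\beta$ and the others
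keep their feedback \emph{rules}. So every closed-loop $\eps$-Nash equilibrium
has $\Rc_N^{\cl}\le\eps$.

\begin{theorem}[Closed-loop rate]\label{thm:closed}
Under Assumptions~\ref{ass:main} and~\ref{ass:closed}, the pair of
Theorem~\ref{thm:open} also satisfies
\[
 \Rc(\bar\alpha,\nu)\le\Rc_N^{\cl}(\alpha)+Cr_N .
\]
\end{theorem}

\begin{proof}
See Subsection~\ref{sec:proof-main}.
\end{proof}

\subsection{Optimality of the rate}

\begin{proposition}\label{prop:sharp}
In case {\rm(P)}, there are $L,c>0$ with the following property. For each $N$
there is a game with $d=2$, satisfying Assumptions~\ref{ass:main}
and~\ref{ass:closed}, and a profile with $\Rc_N^{\op}=\Rc_N^{\cl}=0$, such that
every consistent pair $(\bar\alpha,\nu)$ on the same environment satisfies
\begin{enumerate}
\item[(i)] $\dw_T(\mu^N,\nu)\ge c(\log N)^{-1/2}$ almost surely;
\item[(ii)] $\Rc(\bar\alpha,\nu)\ge c(\log N)^{-1/2}$ if $\E\,\dw_T(\mu^N,\nu)\le T/8$.
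\end{enumerate}
\end{proposition}

\begin{proof}
See Subsection~\ref{sec:proof-sharp}.
\end{proof}

\begin{remark}
By (ii), an exact Nash equilibrium can stay at a distance of order one from all
exact mean field equilibria. A bound that is uniform over the class must
therefore involve approximate equilibria. In case (M), uncontrolled Brownian
motions show that no exponent larger than $1/d$ is possible, because a Gaussian
law on $\R^d$ is at distance at least $cN^{-1/d}$ from all $N$-point measures.
\end{remark}

\subsection{Shadowing of dependent It\^o processes}

The next two theorems involve no game. Consider an environment on which
$(W^0,\dots,W^N)$ is a $\G$-Brownian motion. An \emph{It\^o system} is a family
\[
 X^j_t=X^j_0+\int_0^tb^j_s\,ds+\int_0^t\sigma^j_s\,dW^j_s+\int_0^t\sigma^{0,j}_s\,dW^0_s,
 \qquad 1\le j\le N,
\]
whose coefficients are $\G$-progressive and bounded by $L$, with
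$\frac1N\sum_j\E|X_0^j|^\rho\le L$. An \emph{itinerary} is an $\F$-adapted
process with values in $\{1,\dots,N\}$ which is constant on each interval of a
finite deterministic grid. We abbreviate $b^{I_s}_s$ to $b^I_s$, and likewise
for the other coefficients.

\begin{theorem}[Shadowing by an agent]\label{thm:agent}
Let $(X^j)$ be an It\^o system. Let $K_0$ be an index drawn from a kernel that
depends on $\Gc_0$ and $\xi$, and suppose that $K_0$ is uniform under $\P^1$.
There is an itinerary $I$ such that each $I_t$ is uniform under $\P^1$, and
\[
 S_t:=X_0^{K_0}+\int_0^tb^I_s\,ds+\int_0^t\sigma^I_s\,dB_s+\int_0^t\sigma^{0,I}_s\,dW^0_s
\]
satisfies $\sup_{t\le T}\E\|S-X^{I_t}\|_t^2\le Cr_N^2$.
\end{theorem}

\begin{theorem}[Shadowing by players]\label{thm:players}
Let $(X^j)$ be an It\^o system. Let $(W^0,V^1,\dots,V^N)$ be a $\G$-Brownian
motion with $V^i$ in $\R^m$, and let $\theta^{i,j}$ be $\G$-progressive
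$\R^m$-valued processes bounded by $2L^2$. There are itineraries
$I^1,\dots,I^N$ with the following property. Put
$\theta^i_t:=\theta_t^{i,I^i_t}$ and
$\widetilde V^i:=V^i-\int_0^\cdot\theta^i_s\,ds$. Let $\Ec^i$ be the stochastic
exponential of $\int\theta^i\cdot dV^i$, let $\Q^i:=\Ec^i_T\,\P$, and set
\[
 S^i_t:=X^i_0+\int_0^tb^{I^i}_s\,ds+\int_0^t\sigma^{I^i}_s\,d\widetilde V^i_s
 +\int_0^t\sigma^{0,I^i}_s\,dW^0_s .
\]
Then, for every $t\le T$ and all $\Gc_t$-measurable $F^1,\dots,F^N$ bounded by
one,
\begin{gather}
 \Big|\frac1N\sum_i\E^{\Q^i}F^{I^i_t}-\frac1N\sum_j\E F^j\Big|\le Cr_N^2,\label{eq:pl-law}\\
 \frac1N\sum_i\E^{\Q^i}\Big[1\wedge\|S^i-X^{I^i_t}\|_t^2\Big]\le Cr_N^2.\label{eq:pl-dist}
\end{gather}
\end{theorem}

\begin{proof}[Proofs]
See Subsection~\ref{sec:proof-main}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Closed-loop equilibria as open-loop equilibria}

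The first application is a statement about the $N$-player game alone.

\begin{proposition}\label{prop:loop}
Under Assumptions~\ref{ass:main} and~\ref{ass:closed}, every profile satisfies
\[
 \Rc_N^{\op}(\alpha)\le\Rc_N^{\cl}(\alpha)+Cr_N .
\]
\end{proposition}

\begin{proof}
Combine \eqref{eq:regret} with Theorem~\ref{thm:closed}.
\end{proof}

\begin{remark}
Thus the threat of a reaction by the other players is worth at most $Cr_N$ per
player. Asymptotic equivalence of the two notions of equilibrium is studied in
\cite{Djete}, and quantitative comparisons under semi-monotonicity are given in
\cite{CJR}.
\end{remark}

\subsection{Limit theory for path-dependent McKean--Vlasov control}

Let $V_N$ be the infimum of $\frac1N\sum_iJ_i$ over all profiles on the
canonical space of $(\xi^i,W^i)_{i\le N}$ and $W^0$. Let $V$ be the infimum of
$J(\alpha,\nu)$ over consistent pairs on the canonical space of $W^0$.

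\begin{proposition}\label{prop:control}
Under Assumption~\ref{ass:main} in case {\rm(P)},
\[
 |V_N-V|\le C(\log N)^{-1/2}.
\]
This order is optimal for each sign of $V_N-V$.
\end{proposition}

\begin{proof}
See Subsection~\ref{sec:proof-control}.
\end{proof}

\begin{remark}
For bounded Lipschitz data, this adds a rate to the limit theorem of
\cite{DPT}, and it allows the common noise to be controlled. It also shows that
centralized control does not change the order found for uncontrolled systems in
\cite[Proposition~3.5]{HY}.
\end{remark}

\section{Technical results and proofs}\label{sec:proofs}

In both cases (P) and (M), an It\^o process $Z$ with drift $u$ and diffusion
integrand $v$ satisfies
\begin{equation}\label{eq:doob}
 \E\|Z\|_t^2\le C\,\E|Z_0|^2+C\int_0^t\E\big(|u_s|^2+|v_s|^2\big)\,ds .
\end{equation}
Together with Gr\"onwall's lemma this gives, for a fixed control and two flows,
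\begin{equation}\label{eq:stab}
 |J(\beta,\nu)-J(\beta,\nu')|\le C\sup_{t\le T}\big(\E\,\dw_t(\nu,\nu')^2\big)^{1/2}.
\end{equation}

\subsection{Proofs of the main results}\label{sec:proof-main}

\subsubsection{A streaming code and a weighted law of large numbers}

Let $n\ge2$ be a power of two. Define the sampling times
$\tau_\ell:=\ell T/n^3$ and
\[
 \osc(x):=\max_{\ell<n^3}\ \sup_{\tau_\ell\le s\le\tau_{\ell+1}}|x_s-x_{\tau_\ell}|.
\]

\begin{lemma}\label{lem:code}
There are a constant $C_1$, a countable set of labels, measurable maps
$\Psi_\ell$, and sets of labels $\Tc_\ell$ with $|\Tc_\ell|\le e^{C_1n^2}$ such
that the following holds. For a sequence $(y_\ell)_{0\le\ell<n^3}$ in $\R^d$,
put $\Gamma_{-1}:=\emptyset$ and
$\Gamma_\ell:=\Psi_\ell(\Gamma_{\ell-1},y_\ell)$.
\begin{enumerate}
\item[(i)] The label $\Gamma_\ell$ determines each of $y_0,\dots,y_\ell$ up to
an error $4\sqrt d/n$.
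\item[(ii)] Let $X$ be an It\^o process whose drift and diffusion integrands
are bounded by $2L$. Then $\E\osc(X)^2\le Cn^{-2}$. Outside an event of
probability at most $C(1+\E|X_0|^\rho)n^{-\rho}$, we have $\sup_t|X_t|\le n$,
and every sequence with $\max_\ell|y_\ell-X_{\tau_\ell}|\le1/n$ satisfies
$\Gamma_\ell\in\Tc_\ell$ for all $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1. The code.}
Put $z_\ell:=\lfloor ny_\ell\rfloor\in\Z^d$, and measure distances in $\Z^d$ by
the maximum norm. Group the $z_\ell$ into $n^2$ consecutive batches of $n$
entries. To compress a batch, cut it into $2^p$ equal consecutive parts, with
the least $p$ for which every entry is within $3$ of the first entry of its
part. Store only these $2^p$ first entries. The choice $2^p=n$ always
qualifies.

The label $\Gamma_\ell$ lists the compressed batches before the one containing
$\ell$, followed by the entries of the current batch up to $\ell$. It is a
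function of $\Gamma_{\ell-1}$ and $y_\ell$. It determines each earlier
$z_{\ell'}$ within $3$, which proves (i).

\medskip\noindent\textbf{Step 2. Oscillations.}
By the Burkholder--Davis--Gundy inequality, for $q\ge2$,
\[
 \E\Big[\sup_{s\le t\le s+h}|X_t-X_s|^q\,\Big|\,\Fc_s\Big]\le C_qh^{q/2}.
\]
Summing over the sampling intervals gives $\E\osc(X)^q\le C_qn^{3-3q/2}$. The
case $q=6$ gives $\E\osc(X)^2\le Cn^{-2}$. A large $q$ gives
$\P(\osc(X)>1/n)\le Cn^{-\rho}$.

Batch $a$ corresponds to a time interval of length $T/n^2$. Let $K_a$ be the
least power of two such that, on each of its $K_a$ equal subintervals, $X$
stays within $1/n$ of its value at the left endpoint. Given the past at the
start of the batch, the probability of $\{K_a>2^p\}$ is at most
$C_q2^{p-pq/2}$, for every $q\ge2$. Hence all conditional moments of $K_a$ are
bounded. Let $C_0-1$ bound its conditional mean. Burkholder's inequality for
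the sum of the $n^2$ conditionally centred variables gives
\[
 \P\Big(\sum_aK_a>C_0n^2\Big)\le Cn^{\rho}\,n^{-2\rho}=Cn^{-\rho}.
\]
Finally, $\P(\sup_t|X_t|>n)\le C(1+\E|X_0|^\rho)n^{-\rho}$.

\medskip\noindent\textbf{Step 3. Counting.}
Work outside these three exceptional events, and let
$|y_\ell-X_{\tau_\ell}|\le1/n$ for all $\ell$. If
$|X_{\tau_\ell}-X_{\tau_{\ell'}}|\le1/n$, then $z_\ell$ and $z_{\ell'}$ are
within $3$. So batch $a$ stores at most $K_a$ entries, consecutive stored
entries are within $6$, and the first has norm at most $n^2+2$. Let $\Tc_\ell$
consist of the labels with the last two properties and at most $C_0n^2$
entries in compressed batches. There are at most $2^{C_0n^2}$ choices for the
sizes of these batches. Thus
\[
 |\Tc_\ell|\le2^{C_0n^2}(2n^2+5)^d\,13^{d(C_0n^2+n)}\le e^{C_1n^2}.\qedhere
\]
\end{proof}

In case (P) we use this code and put $M_n:=e^{C_1n^2}$. In case (M) we use a
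single constant label and put $M_n:=1$. Part (ii) remains true with this
convention. From now on, $n$ is the largest power of two with
\begin{equation}\label{eq:n}
 M_n\,n^{22d+30}\le N .
\end{equation}
Maximality gives $1/n\le Cr_N$. If no $n\ge2$ satisfies \eqref{eq:n}, then $N$
is bounded by a constant, and Theorems~\ref{thm:agent} and~\ref{thm:players}
hold with $I\equiv K_0$ and $I^i\equiv i$. We also put
\[
 \delta:=T/n^8,\qquad s_k:=k\delta,
\]
and call $[s_k,s_{k+1})$ the $k$th \emph{block}. The last block includes $T$.
Every sampling time is one of the $s_k$.

The next lemma is a crude weighted form of the estimate of Fournier and Guillin
\cite{FG}.

\begin{lemma}\label{lem:lln}
Let $Z_1,\dots,Z_N$ be independent vectors in $\R^d$ with laws $\gamma_i$, and
let $w$ be a probability vector with Euclidean norm $|w|$. Then
\[
 \E\,\Wc_2\Big(\sum_iw_i\delta_{Z_i},\sum_iw_i\gamma_i\Big)^2
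 \le C\Big(1+\sum_iw_i\E|Z_i|^4\Big)|w|^{2/(d+4)} .
\]
\end{lemma}

\begin{proof}
Put $h:=|w|^{1/(d+4)}\le1$. Let $\Pi z:=h\lfloor z/h\rfloor$ if $|z|\le1/h$,
and $\Pi z:=0$ otherwise. Then $|z-\Pi z|^2\le h^2(d+|z|^4)$, so we may replace
both measures by their images under $\Pi$. These live on at most $Ch^{-2d}$
points, in a set of diameter at most $C/h$. The variances of the masses of
these points sum to at most $|w|^2$. By the Cauchy--Schwarz inequality, the
expected total variation distance is at most $Ch^{-d}|w|$. The expected squared
Wasserstein distance is therefore at most $Ch^{-d-2}|w|=Ch^2$.
\end{proof}

\subsubsection{Shadowing by an agent}

\begin{proof}[Proof of Theorem~\ref{thm:agent}]
For later use, we construct $I$ with the additional property that
\begin{equation}\label{eq:plan}
 \text{the restriction of $I$ to the $k$th block is $\Fc_{s_k}$-measurable.}
\end{equation}

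\noindent\textbf{Step 0. Simple coefficients.}
Take a fine grid $t_j=jh$ that refines the blocks. Replace each coefficient on
$[t_j,t_{j+1})$ by its average over the preceding fine interval, and by zero on
the first. The bound $L$ is preserved, and the coefficients converge in
$L^2(dt\otimes d\P)$ as $h\to0$. Since $N$ is fixed, this changes the $X^i$ and
$S$ by $o(1)$ in $L^2(\Omega;\Cc^d)$, uniformly over itineraries. It therefore
suffices to treat such simple coefficients, with constants independent of $h$.
We write $\Delta_j$ for an increment over $[t_j,t_{j+1}]$.

\medskip\noindent\textbf{Step 1. An auxiliary state.}
Let $\Gamma^i_t$ be the label produced by the samples $X^i_{\tau_\ell}$ with
$\tau_\ell\le t$. Put $\eps:=n^{-2}$. Let $K$ be a uniform index, and let
$\zeta$ be independent of $K$, with density proportional to $e^{-|z|}$ on
$\R^d$. The agent will carry a pair $(\Gamma,Z)$ such that, at each fine time
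$t$,
\begin{equation}\label{eq:inv}
 \Lc^1(\Gamma,Z)=\Lc^1\big(\Gamma^K_t,\ X^K_t+\eps\zeta\big).
\end{equation}
The posterior law of $K$ on the right is the probability vector
\[
 w_i(t)\ \propto\ \1_{\{\Gamma^i_t=\Gamma\}}\exp\big(-|Z-X^i_t|/\eps\big).
\]
We use the following fact repeatedly. Suppose that \eqref{eq:inv} holds and
that an index $K'$ has conditional law $w(t)$ given $\Gc_T$ and $(\Gamma,Z)$.
Then, under $\P^1$,
\begin{equation}\label{eq:bayes}
 (K',\Gamma,Z)\ \text{ has the law of }\ \big(K,\Gamma^K_t,X^K_t+\eps\zeta\big).
\end{equation}
In particular, $\E^1w_i(t)=1/N$.

\medskip\noindent\textbf{Step 2. The construction.}
At time zero, set $y_0:=X_0^{K_0}$, $\Gamma:=\Gamma_0^{K_0}$ and
$Z_0:=y_0+\eps\zeta_0$, where $\zeta_0$ is a freshly drawn copy of $\zeta$.

On a fine interval $[t_j,t_{j+1})$ in block $k$, the value $I_j$ of the
itinerary is drawn from $w(s_k)$, independently for different $j$. This gives
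\eqref{eq:plan}, and $I_j$ is uniform under $\P^1$ by \eqref{eq:bayes}. Let
$\Hc_j$ be generated by $\Gc_{t_j}$, by $\xi$, by $B$ up to $t_j$, and by the
uniform variables used so far, excluding those for $I_j,I_{j+1},\dots$. Given
$\Gc_T\vee\Hc_j$, the increment $\Delta_jS$ has law $\sum_iw_i(s_k)\gamma_i$,
where
\[
 \gamma_i:=\Nc\big(hb^i+\sigma^{0,i}\Delta_jW^0,\ h\sigma^i(\sigma^i)^\top\big).
\]
At time $t_{j+1}$, having seen $\Delta_jS$, the agent draws a second index
$K'_j$. We choose its kernel so that, given $\Gc_T\vee\Hc_j$, the index has law
$w(t_j)$ and $(\Delta_jS,\Delta_jX^{K'_j})$ is an optimal coupling of
\[
 \sum_iw_i(s_k)\gamma_i\qquad\text{and}\qquad\sum_iw_i(t_j)\delta_{\Delta_jX^i}.
\]
Coinciding atoms are split in proportion to their weights. Both measures are
known at time $t_{j+1}$, so the draw is adapted. Set
$Z_{t_{j+1}}:=Z_{t_j}+\Delta_jX^{K'_j}$. By \eqref{eq:bayes}, property
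\eqref{eq:inv} holds at $t_{j+1}$, with the labels from before that time.

If $t_{j+1}=\tau_\ell<T$, the agent also updates its label. It draws $K_\ell$
from the posterior formed with the old labels, puts
$y_\ell:=X^{K_\ell}_{\tau_\ell}$, and replaces $\Gamma$ by
$\Psi_\ell(\Gamma,y_\ell)$. This is the new label of particle $K_\ell$, so
\eqref{eq:inv} is preserved. Note that $\Gamma$ is the label of the sequence
$(y_\ell)$, and that $Z_{\tau_\ell}-y_\ell$ has the law of $\eps\zeta$.

\medskip\noindent\textbf{Step 3. The weights are spread out.}
Divide $\R^d$ into cubes of side $\eps$. Let $N_i$ be the number of particles
that share the label and the cube of particle $i$ at time $t_j$. Their weights
are all at least $e^{-\sqrt d}w_i(t_j)$, so $w_i(t_j)\le e^{\sqrt d}/N_i$.
Therefore
\[
 \E^1|w(t_j)|^2\le\frac1N\sum_i\min\big(1,e^{\sqrt d}/N_i\big).
\]
The particles for which the exceptional event of Lemma~\ref{lem:code} does not
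occur occupy at most $CM_nn^{3d}$ pairs of a label and a cube. Each pair
contributes at most one to $\sum_i1/N_i$. By \eqref{eq:n},
\[
 \E|w(t_j)|^2\le CM_nn^{3d}/N+Cn^{-\rho}\le Cn^{-2d-8}.
\]
Jensen's inequality gives
\begin{equation}\label{eq:spread}
 \E|w(t_j)|^{2/(d+4)}\le Cn^{-2}.
\end{equation}

\noindent\textbf{Step 4. The weights vary little within a block.}
If $w,w'$ are probability vectors with $w'_i\propto w_ie^{u_i}$, then
\[
 \|w-w'\|_1\le2\sum_i(w_i+w'_i)|u_i| .
\]
Indeed, if $\sum_iw_ie^{u_i}\le1$, then $(w_i-w'_i)^+\le w_i|u_i|$. Otherwise
exchange the roles of $w$ and $w'$.

Labels are constant on a block. So this applies to $w(s_k)$ and $w(t_j)$, with
\[
 \eps|u_i|\le|Z_{t_j}-Z_{s_k}|+|X^i_{t_j}-X^i_{s_k}| .
\]
Given $\Hc_j$, the increment $\Delta_jZ$ has mean $h\sum_iw_i(t_j)b^i$ and
second moment at most $Ch$. Hence $\E|Z_{t_j}-Z_{s_k}|\le C\sqrt\delta$. The
increments of $X^i$ are $\Gc_T$-measurable, and both weights have $\P^1$-mean
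$1/N$. With $D_j:=\|w(s_k)-w(t_j)\|_1$, we conclude that
\begin{equation}\label{eq:slow}
 \E D_j\le C\sqrt\delta/\eps\le Cn^{-2}.
\end{equation}

\noindent\textbf{Step 5. The agent stays close to $Z$.}
Put $e_j:=\Delta_jS-\Delta_jZ$. Given $\Hc_j$, the two increments have means
$h\sum_iw_i(s_k)b^i$ and $h\sum_iw_i(t_j)b^i$. Thus
$|\E[e_j\mid\Hc_j]|\le LhD_j$.

For the second moment, we pass through the measure $\sum_iw_i(t_j)\gamma_i$.
Its squared distance to $\sum_iw_i(s_k)\gamma_i$ is at most
$2\sum_i|w_i(s_k)-w_i(t_j)|\int|y|^2\,d\gamma_i$. Given $\Hc_j$ and
$\Delta_jW^0$, the $\Delta_jX^i$ are independent with laws $\gamma_i$, so
Lemma~\ref{lem:lln} applies to $\Delta_jX^i/\sqrt h$. Therefore
\[
 \E\big[|e_j|^2\mid\Hc_j\big]\le Ch\big(D_j+|w(t_j)|^{2/(d+4)}\big).
\]
Split $\sum e_j$ into its martingale and predictable parts. Doob's inequality,
the bound $D_j^2\le2D_j$, \eqref{eq:spread} and \eqref{eq:slow} give
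\begin{equation}\label{eq:SZ}
 \E\max_j|S_{t_j}-Z_{t_j}|^2\le Cn^{-2}.
\end{equation}

\noindent\textbf{Step 6. Conclusion.}
Let $t$ lie in block $k$. In case (M),
\[
 |S_t-X_t^{I_t}|\le2\osc(S)+2\osc(X^{I_t})+|S_{s_k}-Z_{s_k}|+|Z_{s_k}-X^{I_t}_{s_k}|,
\]
and the last term has the law of $\eps|\zeta|$ by \eqref{eq:bayes}.

In case (P), particle $I_t$ has the same label as the sequence $(y_\ell)$. By
Lemma~\ref{lem:code}(i), $|X^{I_t}_{\tau_\ell}-y_\ell|\le8\sqrt d/n$ whenever
$\tau_\ell\le s_k$. Hence
\[
 \|S-X^{I_t}\|_t\le\osc(S)+\osc(X^{I_t})+\max_j|S_{t_j}-Z_{t_j}|
 +\max_\ell|Z_{\tau_\ell}-y_\ell|+\frac{8\sqrt d}n .
\]
The second maximum has second moment at most
$\eps^2(n^3\E|\zeta|^4)^{1/2}\le Cn^{-2}$.

In both cases $\E\osc(X^{I_t})^2=\frac1N\sum_i\E\osc(X^i)^2$, because $I_t$ is
uniform under $\P^1$. Lemma~\ref{lem:code}(ii) and \eqref{eq:SZ} now give
$\E\|S-X^{I_t}\|_t^2\le Cn^{-2}$.
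\end{proof}

\subsubsection{Shadowing by players}

By \eqref{eq:plan}, the agent does not react to its own noise during a block.
A player can therefore copy its behaviour one block at a time.

\begin{proof}[Proof of Theorem~\ref{thm:players}]
Let $I$ and $S$ be given by Theorem~\ref{thm:agent}, with $K_0$ drawn
uniformly. The restriction $\iota_k$ of $I$ to block $k$ is called its
\emph{plan}. There are finitely many possible plans.

\medskip\noindent\textbf{Step 1. Cells.}
Fix a smooth $\psi\ge0$, supported in $[-1,1]^d$, with
$\sum_{z\in\Z^d}\psi(\cdot-z)=1$. Put $\eta:=n^{-9}/(2\sqrt d)$. To
\emph{round} $y\in\R^d$ is to draw the point $\eta z$ with probability
$\psi(y/\eta-z)$.

Let $\hat S_0$ be a rounding of $S_0$, and let $\hat S_{k+1}$ be a rounding of
$\hat S_k+S_{s_{k+1}}-S_{s_k}$. Then $|\hat S_k-S_{s_k}|\le1/n$ for all $k$. At
the sampling times, feed these rounded values to the code. The \emph{cell}
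$\chi_k$ is the pair formed by the current label and $\hat S_k$.

A cell determines a step path $\hat x(\chi_k)$. In case (P) it is decoded from
the label and held constant after the last sample. In case (M) it is the
constant $\hat S_k$. For $t$ in block $k$,
\begin{equation}\label{eq:decode}
 \|S-\hat x(\chi_k)\|_t\le2\osc(S)+C/n .
\end{equation}
Call a cell \emph{typical} if its label lies in the relevant $\Tc_\ell$ and its
position has norm at most $n+1$. For each $k$ there are at most $CM_nn^{10d}$
typical cells.

\medskip\noindent\textbf{Step 2. The itineraries.}
Define the $\Gc_{s_k}$-measurable quantities
\[
 q_k(\chi):=\P^1(\chi_k=\chi),\qquad
 p_k(\iota\mid\chi):=\P^1(\iota_k=\iota\mid\chi_k=\chi),
\]
with a fixed plan used when $q_k(\chi)=0$. Player $i$ computes cells $\chi^i_k$
from its own process $S^i$, by the rule of Step~1. At time $s_k$ it draws a
plan $\iota^i_k$ from $p_k(\cdot\mid\chi^i_k)$, and follows it during the
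block. This defines $I^i$ and $S^i$ recursively.

Under $\Q^i$, the process $(\widetilde V^i,W^0)$ is a Brownian motion, so $S^i$
is an It\^o process with bounded coefficients. Thus \eqref{eq:decode} holds for
$S^i$, and Lemma~\ref{lem:code}(ii) gives
\begin{equation}\label{eq:atyp}
 \frac1N\sum_i\Q^i(\chi_k^i\text{ is not typical})\le Cn^{-\rho}\le Cn^{-10}.
\end{equation}
Put
\[
 q^i_k(\chi):=\E^1\big[\Ec^i_{s_k}\1_{\{\chi^i_k=\chi\}}\big],\qquad
 \bar q_k:=\frac1N\sum_iq^i_k .
\]
These are $\Gc_{s_k}$-measurable, and $\bar q_0=q_0$. We will prove that
\begin{equation}\label{eq:tv}
 \E\|\bar q_k-q_k\|_1\le Cn^{-2}\qquad\text{for all }k<n^8 .
\end{equation}

\noindent\textbf{Step 3. One block.}
Fix $k$ and a plan $\iota$. With all integrals taken over the block, put
\[
 R:=\int b^\iota\,ds+\int\sigma^{0,\iota}\,dW^0,\qquad
 \Sigma:=\int\sigma^\iota(\sigma^\iota)^\top ds,\qquad
 M^i:=\int\sigma^\iota\,(dV^i-\theta^{i,\iota}\,ds).
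\]
Let $G^i$ be the stochastic exponential of $\int\theta^{i,\iota}\cdot dV^i$
over the block. All of these are defined on the environment.

Let $\chi$ be a cell with position $\hat s$. For a signed measure on $\R^d$,
let $H_{\chi,\iota}$ denote the linear operation of translating by $\hat s+R$,
rounding, and updating the label if required. It yields a signed measure on
cells. By \eqref{eq:plan}, given $\Gc_T\vee\Fc_{s_k}$, the increment of $S$
over the block has law $\Nc(R,\Sigma)$ on $\{\iota_k=\iota\}$. Hence
\begin{align*}
 q_{k+1}&=\sum_{\chi,\iota}q_k(\chi)\,p_k(\iota\mid\chi)\,H_{\chi,\iota}\,\Nc(0,\Sigma),\\
 q^i_{k+1}&=\sum_{\chi,\iota}q^i_k(\chi)\,p_k(\iota\mid\chi)\,H_{\chi,\iota}\big(G^i\delta_{M^i}\big).
\end{align*}
With $v_i(\chi):=q^i_k(\chi)/N$ and
\[
 \Delta_{\chi,\iota}:=\sum_iv_i(\chi)\big(G^i\delta_{M^i}-\Nc(0,\Sigma)\big),
\]
it follows that
\begin{equation}\label{eq:rec}
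 \|\bar q_{k+1}-q_{k+1}\|_1\le\|\bar q_k-q_k\|_1
 +\sum_{\chi,\iota}p_k(\iota\mid\chi)\,\|H_{\chi,\iota}\Delta_{\chi,\iota}\|_1 .
\end{equation}

\noindent\textbf{Step 4. A Fourier estimate.}
Fix $\chi$ and $\iota$, drop them from the notation, and write $\E_k$ for
expectation given $\Gc_{s_k}$. Let $M^i_t$ and $G^i_t$ be the running versions
of $M^i$ and $G^i$. For $u\in\R^d$, put
\[
 \Lambda_t:=\sum_iv_iG^i_te^{\mathrm iu\cdot M^i_t},\qquad
 a_t:=\frac12\int_{s_k}^t|(\sigma^\iota_s)^\top u|^2\,ds .
\]
In It\^o's formula the terms in $\theta^{i,\iota}\,dt$ cancel, and we obtain
\[
 d\Lambda_t=-\Lambda_t\,da_t+dO_t,\qquad
 dO_t:=\sum_iv_iG^i_te^{\mathrm iu\cdot M^i_t}
 \big(\theta^{i,\iota}_t+\mathrm i(\sigma^\iota_t)^\top u\big)\cdot dV^i_t,
\]
with $O_{s_k}=0$. Solving this linear equation and integrating by parts gives
\[
 \Lambda_t-\Lambda_{s_k}e^{-a_t}=O_t-e^{-a_t}\int_{s_k}^tO_se^{a_s}\,da_s .
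\]
Since $a$ is nondecreasing, the right side has modulus at most $2\sup_s|O_s|$.
At $t=s_{k+1}$, the left side is the Fourier transform $\hat\Delta(u)$. The
$V^i$ are orthogonal and $\E_k(G^i_t)^2\le C$. Doob's inequality therefore
gives
\[
 \E_k|\hat\Delta(u)|\le C\sqrt\delta\,(1+|u|)\,|v| .
\]
This argument allows $\sigma^\iota$ and $\theta^{i,\iota}$ to depend on all the
$V^i$.

By Fourier inversion, the mass that $H\Delta$ gives to any one cell has modulus
at most
\[
 \Xi:=C\int|\hat\psi(u)|\,|\hat\Delta(u/\eta)|\,du,\qquad\text{and}\qquad
 \E_k\Xi\le C\sqrt\delta\,\eta^{-1}|v|\le Cn^5|v| .
\]
Increments of norm at most $n^{-3}$ can reach at most $Cn^{6d}$ cells. Larger
increments are rare. Indeed, under the measure tilted by $G^i$, the process
$M^i$ is a martingale with bracket at most $Cn^{-8}$. So
$\E_k[G^i\1_{\{|M^i|>n^{-3}\}}]\le Cn^{-10}$, and the same tail bound holds for
$\Nc(0,\Sigma)$. Since $\sum_iv_i=\bar q_k(\chi)$,
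\begin{equation}\label{eq:onestep}
 \E_k\|H\Delta\|_1\le\min\Big\{Cn^{6d+5}|v(\chi)|+Cn^{-10}\bar q_k(\chi),\ \ 2\bar q_k(\chi)\Big\}.
\end{equation}

\noindent\textbf{Step 5. Summation.}
Use the first bound in \eqref{eq:onestep} for typical cells and the second for
the others. We have $\E\sum_\chi\bar q_k(\chi)=1$ and
\[
 \E\sum_\chi|v(\chi)|^2\le\frac1{N^2}\sum_i\E\big(\E^1\Ec^i_{s_k}\big)^2\le\frac CN .
\]
By the Cauchy--Schwarz inequality, \eqref{eq:atyp} and \eqref{eq:n}, the last
sum in \eqref{eq:rec} has expectation at most
\[
 Cn^{6d+5}\big(M_nn^{10d}/N\big)^{1/2}+Cn^{-10}\le Cn^{-10}.
\]
There are $n^8$ blocks, so \eqref{eq:tv} follows.

\medskip\noindent\textbf{Step 6. Conclusion.}
Let $t$ lie in block $k$, and let the $F(\chi,\iota)$ be $\Gc_t$-measurable and
bounded by one. The players and the agent choose plans with the same kernel
$p_k$, and $\E|\Ec^i_t-\Ec^i_{s_k}|\le C\sqrt\delta$. So \eqref{eq:tv} gives
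\[
 \Big|\frac1N\sum_i\E^{\Q^i}F(\chi^i_k,\iota^i_k)-\E F(\chi_k,\iota_k)\Big|\le Cn^{-2}.
\]
The choice $F(\chi,\iota)=F^{\iota(t)}$ proves \eqref{eq:pl-law}, because $I_t$
is uniform under $\P^1$.

Next take $F(\chi,\iota)=1\wedge\|\hat x(\chi)-X^{\iota(t)}\|_t^2$. By
\eqref{eq:decode} and Theorem~\ref{thm:agent}, $\E F(\chi_k,\iota_k)\le Cr_N^2$.
Combining this with \eqref{eq:decode} for $S^i$ under $\Q^i$ proves
\eqref{eq:pl-dist}.
\end{proof}

\subsubsection{From shadowing to equilibria}

\begin{proof}[Proof of Theorems~\ref{thm:open} and~\ref{thm:closed}]
\noindent\textbf{Step 1. The consistent pair.}
The states of the players form an It\^o system. Draw $K_0$ so that, under
$\P^1$, it is uniform and $(\xi,\xi^{K_0})$ is an optimal coupling of $\lambda$
and $\frac1N\sum_i\delta_{\xi^i}$. By Lemma~\ref{lem:lln},
\[
 \E|\xi-\xi^{K_0}|^2\le CN^{-1/(d+4)}\le Cr_N^2 .
\]
Take $I$ and $S$ from Theorem~\ref{thm:agent}, and set
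$\bar\alpha_t:=\alpha_t^{I_t}$. Let $(\bar\alpha,\nu)$ be the corresponding
consistent pair and $Y$ its state. Since $I_t$ is uniform under $\P^1$, we have
$\Lc^1(\bar\alpha_t)=\frac1N\sum_i\delta_{\alpha^i_t}$ and
\[
 \E\,\dw_t(\nu,\mu^N)^2\le\varphi(t):=\E\|Y-X^{I_t}\|_t^2 .
\]
The processes $Y$ and $S$ use the same action and the same noises. Their
coefficients at time $s$ thus differ by at most
$L(\|Y-X^{I_s}\|_s+\dw_s(\nu,\mu^N))$. By \eqref{eq:doob} and
Theorem~\ref{thm:agent},
\[
 \varphi(t)\le2\E\|Y-S\|_t^2+Cr_N^2\le Cr_N^2+C\int_0^t\varphi(s)\,ds .
\]
Hence $\varphi\le Cr_N^2$. Uniformity of $I_t$ also gives
\[
 \E f\big(t,X^{I_t},\mu^N,\bar\alpha_t\big)=\frac1N\sum_i\E f(t,X^i,\mu^N,\alpha^i_t),
\]
and likewise for $g$. The Lipschitz condition now yields \eqref{eq:close}.

Put $v_*:=\inf_\beta J(\beta,\mu^N)$, the best cost of a mean field agent
against the flow $\mu^N$. By \eqref{eq:close} and \eqref{eq:stab},
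\begin{equation}\label{eq:reduce}
 \Big|\Rc(\bar\alpha,\nu)-\Big(\frac1N\sum_iJ_i-v_*\Big)\Big|\le Cr_N .
\end{equation}
It remains to compare $v_*$ with the best responses of the players.

\medskip\noindent\textbf{Step 2. An open-loop deviation hardly moves the flow.}
Let player $i$ deviate to $\beta$, and call the new states $\tilde X^j$ and
their empirical law $\tilde\mu^N$. The coefficients are bounded, so
$\E\|\tilde X^i-X^i\|_t^2\le C$. Applying \eqref{eq:doob} to the other players
shows that $\varphi_1(t):=\frac1N\sum_j\E\|\tilde X^j-X^j\|_t^2$ satisfies
$\varphi_1(t)\le C/N+C\int_0^t\varphi_1$. Hence
$\E\,\dw_t(\tilde\mu^N,\mu^N)^2\le C/N$.

Let $\hat J_i(\beta)$ be the cost of player $i$ when its state and cost are
computed with the original flow $\mu^N$. As in \eqref{eq:stab},
\begin{equation}\label{eq:hat}
 |J_i^{\op}(\beta)-\hat J_i(\beta)|\le CN^{-1/2}.
\end{equation}

\noindent\textbf{Step 3. The agent imitates the players.}
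Take any deviations $\beta^1,\dots,\beta^N$. Their states against the fixed
flow $\mu^N$ form an It\^o system. Repeat Step~1 for this system, with the
agent also facing $\mu^N$. We obtain a control whose cost is within $Cr_N$ of
$\frac1N\sum_i\hat J_i(\beta^i)$. Thus
\begin{equation}\label{eq:lower}
 v_*\le\frac1N\sum_i\inf\hat J_i+Cr_N .
\end{equation}

\noindent\textbf{Step 4. The players imitate the agent.}
Fix a mean field control $\beta$. Enlarge the environment by $N$ independent
copies of the private space. Let $\beta^j$ and $Y^j$ be the corresponding
copies of $\beta$ and of its state against $\mu^N$. The $Y^j$ form an It\^o
system, driven by $W^0$ and the copies of $B$, and their average cost is
$J(\beta,\mu^N)$. By Lemma~\ref{lem:lln}, we can relabel them, by a permutation
known at time zero, so that
\[
 \frac1N\sum_i\E|\xi^i-Y_0^i|^2\le Cr_N^2 .
\]
Apply Theorem~\ref{thm:players} to this system with $V^i=W^i$. In the open-loop
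case take $\theta^{i,j}=0$. In the closed-loop case let $\theta^{i,j}$ be
\eqref{eq:theta} with $\beta^j$ in place of $\beta$. Player $i$ uses the
deviation $\hat\beta^i_t:=\beta_t^{I^i_t}$.

In the open-loop case, let $\hat X^i$ be its state against the fixed flow
$\mu^N$. In the closed-loop case, let $\hat X^i:=X^i$. In both cases,
$\hat X_0^i=\xi^i$ and
\[
 d\hat X^i_t=b(t,\hat X^i,\mu^N,\hat\beta^i_t)\,dt
 +\sigma(t,\hat X^i,\mu^N,\hat\beta^i_t)\,d\widetilde V^i_t
 +\sigma_0(t,\hat X^i,\mu^N,\hat\beta^i_t)\,dW^0_t .
\]
These coefficients are bounded and Lipschitz. So they differ from those of
$S^i$ by at most
\begin{equation}\label{eq:coef}
 L\|\hat X^i-S^i\|_t+2L\big(1\wedge\|S^i-Y^{I^i_t}\|_t\big).
\end{equation}
Apply \eqref{eq:doob} under $\Q^i$ and average over $i$. By \eqref{eq:pl-dist}
and Gr\"onwall's lemma,
\[
 \sup_{t\le T}\frac1N\sum_i\E^{\Q^i}\|\hat X^i-S^i\|_t^2\le Cr_N^2 .
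\]
The bound \eqref{eq:coef} also applies to $f$ and $g$. We may therefore replace
$\hat X^i$ by $Y^{I^i_t}$ in the cost at time $t$, at an average price $Cr_N$.
Now use \eqref{eq:pl-law} with $F^j=f(t,Y^j,\mu^N,\beta^j_t)/L$ and with
$F^j=g(Y^j,\mu^N)/L$. This gives
\[
 \frac1N\sum_i\E^{\Q^i}\Big[\int_0^Tf(t,\hat X^i,\mu^N,\hat\beta^i_t)\,dt+g(\hat X^i,\mu^N)\Big]
 \le J(\beta,\mu^N)+Cr_N .
\]
Freeze the added copies and the private randomization. Each $\hat\beta^i$
becomes a $\G$-progressive deviation. In the closed-loop case, $\Ec^i_T$
becomes the density of $\P^{i,\hat\beta^i}$. So the $i$th expectation above is
at least $\inf\hat J_i$ in the open-loop case, and at least $\inf J_i^{\cl}$ in
the closed-loop case. Taking the infimum over $\beta$, we obtain
\begin{equation}\label{eq:upper}
 \frac1N\sum_i\inf\hat J_i\le v_*+Cr_N,\qquad
 \frac1N\sum_i\inf J_i^{\cl}\le v_*+Cr_N,
\end{equation}
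the second under Assumption~\ref{ass:closed}.

The bound \eqref{eq:regret} follows from \eqref{eq:reduce}, \eqref{eq:hat},
\eqref{eq:lower} and the first inequality in \eqref{eq:upper}.
Theorem~\ref{thm:closed} follows from \eqref{eq:reduce} and the second.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:converse}}\label{sec:proof-converse}

\begin{proof}
Enlarge the environment by $N$ copies of the private space. Let
$(\xi^i,W^i,\alpha^i,Y^i)$ be the copies of $(\xi,B,\bar\alpha,Y)$, and let
$\nu^N$ be the empirical law of the $Y^i$. Given the original environment, the
$Y^i$ are independent with law $\nu$. We claim that
\[
 \sup_{t\le T}\E\,\dw_t(\nu^N,\nu)^2\le Cr_N^2 .
\]
In case (M) this is Lemma~\ref{lem:lln}, applied conditionally. In case (P) we
use \cite[Theorem~2.1 and Corollary~4.8]{HY}: for conditionally independent
copies of an It\^o process with bounded coefficients and an initial moment of
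order larger than two, the expected squared supremum-norm Wasserstein distance
between the empirical law and the conditional law is at most $C/\log N$.

Let $X^i$ be the states of the profile $(\alpha^i)$. We have
\[
 \dw_t(\mu^N,\nu)^2\le\frac2N\sum_i\|X^i-Y^i\|_t^2+2\,\dw_t(\nu^N,\nu)^2 .
\]
With \eqref{eq:doob} and Gr\"onwall's lemma, this gives the first bound in
\eqref{eq:close}. As in \eqref{eq:stab}, $|J_i-J(\bar\alpha,\nu)|\le Cr_N$ for
every $i$, which gives the second.

Let player $i$ deviate to $\beta$. By \eqref{eq:hat} and \eqref{eq:stab}, its
cost is within $Cr_N$ of the cost of $\beta$ against $\nu$. Freezing the
private spaces of the other players turns $\beta$ into a mean field control.
Hence
\[
 J_i^{\op}(\beta)\ge J(\bar\alpha,\nu)-\eps-Cr_N\ge J_i-\eps-Cr_N .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sharp}}\label{sec:proof-sharp}

\begin{proof}
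Let $D(\nu)$ be the quadratic Wasserstein distance, for the supremum norm on
$[0,T/2]$, between Wiener measure and the law of the first coordinate under
$\nu$. The quantization theorem of Dereich and Scheutzow \cite[Theorem~1.1]{DS}
gives a constant $c_0>0$ such that
\[
 D(\mu)\ge\kappa:=c_0(\log N)^{-1/2}
\]
for every $\mu$ with at most $N$ atoms. Decrease $c_0$ so that $\kappa\le1$ for
all $N\ge2$.

Take $d=m=2$, $m_0=0$, $\lambda=\delta_0$ and $A=\{0,1\}$. Let $b=(0,a)$,
$\sigma=\mathrm{Id}$, $g=0$ and
\[
 f(t,x,\nu,a):=a\,\1_{\{t\ge T/2\}}\big(\kappa-1\wedge D(\nu)\big).
\]
Both assumptions hold with $L$ independent of $N$. Under any deviation of
either type, the first coordinates of the players remain independent Brownian
motions. Since $\kappa-1\wedge D(\mu^N)\le0$, the profile $\alpha^i\equiv1$ has
zero regret in both senses.

Every consistent pair has $D(\nu)=0$. This gives
$\dw_T(\mu^N,\nu)\ge\kappa$, which is (i), and also
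\[
 \Rc(\bar\alpha,\nu)=\kappa\,\E\int_{T/2}^T\bar\alpha_t\,dt .
\]
The increment of the second coordinate over $[T/2,T]$ is a $2$-Lipschitz
function of the path. Its expected average is $T/2$ under $\mu^N$, and
$\E\int_{T/2}^T\bar\alpha_t\,dt$ under $\nu$. If $\E\,\dw_T(\mu^N,\nu)\le T/8$,
the latter is at least $T/4$. Hence $\Rc(\bar\alpha,\nu)\ge\kappa T/4$, which
is (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:control}}\label{sec:proof-control}

\begin{proof}
Given a profile, take the pair $(\bar\alpha,\nu)$ of Theorem~\ref{thm:open} and
freeze $(\xi^i,W^i)_{i\le N}$, as in \cite{Munoz}. Almost every frozen pair is
consistent on the canonical space of $W^0$. Thus $V\le J(\bar\alpha,\nu)$, and
\eqref{eq:close} gives $V\le V_N+Cr_N$.

Conversely, the proof of \eqref{eq:close} in
Subsection~\ref{sec:proof-converse} applies to any consistent pair. Freezing
the copies of $U$ in the resulting profile gives $V_N\le V+Cr_N$.

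For optimality, let the states be uncontrolled Brownian motions started at
zero. Take $f=0$ and $g(x,\nu)=\pm(1\wedge D(\nu))$, with $D$ as in
Subsection~\ref{sec:proof-sharp}. Then $V=0$ and
$\pm V_N\ge c_0(\log N)^{-1/2}$.
\end{proof}

\end{document}
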